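\documentclass[10pt,notitlepage]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{The dominant symmetry line for ordered orbits of the standard map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study ordered solutions of $x_{n+1}-2x_n+x_{n-1}=k\sin x_n$, that is, the
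Birkhoff orbits of the standard map. Two long-standing numerical observations
concern these orbits: every minimax periodic orbit meets the ``dominant''
symmetry line $x=\pi$, and every cantorus has a single family of gaps. We prove
both for all $k>4/3$ and all rotation numbers. We also prove the first one for
all $k>0$ if the rotation number $p/q$ satisfies $p\equiv\pm1$ or
$2p\equiv\pm1$ modulo $q$. In each of these cases there are exactly two Birkhoff
periodic orbits with rotation number $p/q$, and their residues are nonzero and of
opposite sign. The proof bounds the number of stable real solutions by counting
complex solutions with positive imaginary part.
\end{abstract}

\section{Introduction}

We consider the nonlinear recurrence
\[
(P)\qquad x_{n+1}-2x_n+x_{n-1}=k\sin x_n\qquad\text{for } n\in\Z,
\]
where $k>0$. A real sequence $x$ solves $(P)$ exactly when the points
$(x_n,x_n-x_{n-1})$ form an orbit of the standard map
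\[
S(\theta,I)=(\theta+I+k\sin\theta,\;I+k\sin\theta),
\]
which we regard as a map of the cylinder $(\R/2\pi\Z)\times\R$. Two solutions
give the same orbit on the cylinder if and only if they differ by a translation
$(\tau_{i,j}x)_n=x_{n+i}+2\pi j$ with $i,j\in\Z$. Problem $(P)$ also describes
the equilibria of the Frenkel--Kontorova chain, whose formal energy is
\begin{equation}\label{action}
\sum_n\Big(\frac12(x_{n+1}-x_n)^2-k\cos x_n\Big).
\end{equation}
A solution is \emph{minimal} if no finitely supported variation lowers
\eqref{action}. A sequence is \emph{Birkhoff} if it is comparable, in the
componentwise order, with each of its translates. The theory of Aubry and Mather
\cite{AL,Ma82,Ba} shows that minimal solutions are Birkhoff, and that they exist
for every rotation number $\omega=\lim x_n/(2\pi n)$.

For coprime integers $p$ and $q\ge1$, let
\[
X_{p,q}:=\{x\in\R^\Z:\ x_{n+q}=x_n+2\pi p\text{ for all }n\}.
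\]
The \emph{residue} of a solution in $X_{p,q}$ is
$\frac14(2-\operatorname{tr}DS^q)$, evaluated on its orbit. There are always at
least two Birkhoff orbits in $X_{p,q}$, a minimizing one and a minimax one, see
\cite{Me92}. Their residues are the basis of Greene's criterion \cite{Gr} for the
breakup of invariant circles. In computations these orbits are found on the
symmetry lines of $S$, and one of the lines plays a special role. For every
rotation number, the minimax orbit is seen to have a point on $\{\theta=\pi\}$,
where the potential is maximal. This line is therefore called the \emph{dominant
symmetry line}, see \cite{SK,Mac,Me92}. For irrational rotation numbers there is
a related observation: each cantorus of the standard map appears to have only one
family of gaps, see \cite[Section II.B]{Me15}. We know of no proof of either
observation away from limiting values of $k$.

We shall work under one of the following two assumptions.
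\begin{itemize}
\item[(K)] $k>\frac43$.
\item[(R)] $p\equiv\pm1\pmod q$ or $2p\equiv\pm1\pmod q$.
\end{itemize}
Assumption (K) places no restriction on the rotation number, and (R) places none
on $k$. Our main result reads as follows.

\begin{theorem}\label{main}
Let $k>0$, let $p$ and $q\ge 1$ be coprime, and suppose that (K) or (R) holds.
Then $X_{p,q}$ contains exactly two Birkhoff solutions of $(P)$, up to
translation. One of them is minimal, has negative residue and has no entry in
$\pi+2\pi\Z$. The other one, which is therefore the minimax orbit, has positive
residue and is represented by a solution $w$ with
\[
w_0=\pi\qquad\text{and}\qquad w_{-n}=2\pi-w_n\quad\text{for all }n\in\Z .
\]
\end{theorem}

Since the residues do not vanish, the implicit function theorem yields the
following.

\begin{corollary}
For every $p/q$, the two Birkhoff orbits depend analytically on
$k\in(\frac43,\infty)$, and no further orbit in $X_{p,q}$ bifurcates from them.
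If (R) holds, this is true on $(0,\infty)$.
\end{corollary}

Now let $\omega$ be irrational. We recall from \cite{AL} and
\cite[Section 4]{Ba} that there is a strictly increasing \emph{hull function}
$h:\R\to\R$ with $h(t+1)=h(t)+2\pi$ and the following two properties. The
sequences
\[
x^\pm(t):=\big(h(t+n\omega\pm0)\big)_{n\in\Z},\qquad t\in\R,
\]
are minimal solutions, and every minimal solution $x$ with rotation number
$\omega$ satisfies $x^-(t)\le x\le x^+(t)$ for some $t$. The orbits $x^\pm(t)$
make up the Aubry--Mather set. Its gaps correspond to the jumps of $h$, and two
gaps belong to the same family if the jump points differ by an element of
$\Z+\omega\Z$.

\begin{theorem}\label{cantori}
Suppose that (K) holds, and let $\omega$ be irrational. After a shift of $t$, the
hull function is discontinuous precisely on $\Z+\omega\Z$, and
\[
h(-t+0)=2\pi-h(t-0)\qquad\text{for all }t\in\R .
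\]
Thus the Aubry--Mather set has exactly one family of gaps, and this family
contains a gap centered at $\pi$. Moreover, every minimal solution with rotation
number $\omega$ is one of the sequences $x^\pm(t)$.
\end{theorem}

\begin{remark}
(i) Assumption (K) is the range in which Mather \cite{Ma84} proved that $S$ has
no rotational invariant circles.

(ii) Assumption (R) covers the rotation numbers $\pm\frac1q$ and, for odd $q$,
$\frac12\pm\frac1{2q}$ modulo $1$. In particular it covers all $p/q$ with
$q\le6$. Here Theorem~\ref{main} includes the nearly integrable regime, where the
residues are only of order $k^q$.

(iii) The conclusions depend on the form of the nonlinearity. When a second
harmonic is added to $\sin x$, symmetric orbits can exchange their stability
\cite{KM}, and cantori can have several families of gaps \cite{BM}.

(iv) We do not settle the two observations for all parameters. For
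$k\le\frac43$, the statement on cantori remains open, and so does the periodic
statement outside (R). The first rotation number not covered is $\frac27$.
\end{remark}

The earlier results known to us are perturbative. For large $k$, minimal
solutions stay near the bottoms of the wells, where the potential is convex. This
underlies the work of Goroff \cite{Go} and the anti-integrable limit of Aubry and
Abramovici \cite{AA}. Closest to Theorem~\ref{cantori} is a theorem of Veerman
and Tangerman \cite{VT}, who obtain a single family of gaps under hypotheses
designed for large nonlinearity. For fixed $p/q$ and $k\to0$, the signs of the
residues can be read off from the first resonant term of the Lindstedt series,
see \cite{GP} for the relevant recursion, but the admissible range of $k$ then
depends on $p/q$.

We use neither convexity of the energy nor a small parameter. We add a small
imaginary force to $(P)$. Every stable real solution then moves into the upper
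half-space, where solutions can be counted by Rouch\'e's theorem. The difficulty
is to keep these complex solutions in a prescribed region as $k$ varies. Under
(K) this follows from a Harnack inequality for the imaginary part, which is a
complex version of the estimate in \cite{Ma84}, see also \cite{MP}. Under (R) it
follows from a maximum principle for the real part. The argument is modelled on
the use of the complex plane in one-dimensional dynamics, as in Fatou's bound on
the number of attracting cycles and in Epstein's work with Herglotz functions
\cite{Ep}. Selecting a solution by the sign of its imaginary part is also
familiar from self-consistent equations for resolvents, see e.g.\ \cite{HRS}. The
real comparison arguments which we need are standard, see e.g.\ \cite{An}.

Section~\ref{sec2} treats a finite system associated with $(P)$. It contains the
counting principle, the barrier for $k>\frac43$, and a uniqueness result for
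minimal solutions. Theorems~\ref{main} and~\ref{cantori} are proved in
Section~\ref{sec3}. A comparison lemma is verified in the appendix.

\subsection{Notation}

We write $\Delta x_n=x_{n+1}-2x_n+x_{n-1}$. Inequalities between sequences or
vectors, including strict ones, are meant in every component, and $[u,u']$ is the
order interval. Scalar functions act on vectors componentwise, and $e_j$ is the
$j$-th unit vector. The points of $\cT:=\pi+2\pi\Z$ are called \emph{tops}. For
$\kappa>0$, let $\lambda(\kappa)\in(0,1)$ solve
$\lambda+\lambda^{-1}=2+\kappa$, and put
\[
\sigma(\kappa):=\kappa+2\lambda(\kappa)-2=2\kappa-\sqrt{\kappa^2+4\kappa}.
\]
Then $\sigma(\kappa)>0$ if and only if $\kappa>\frac43$. We abbreviate
$\lambda=\lambda(k)$ and $\sigma=\sigma(k)$.

On $X_{p,q}$, the translation $\tau_{i,j}$ depends only on $ip+jq$. Hence
$\tau_{i,j}=\tau^{ip+jq}$ for a single translation $\tau$, which increases
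$x_1+\dots+x_q$ by $2\pi$. So $x\in X_{p,q}$ is Birkhoff if and only if
$x\le\tau x$. The reflection
\[
(\cR x)_n:=2\pi-x_{-n}
\]
preserves $(P)$, the energy and $X_{p,q}$. It reverses the order and satisfies
$\cR\tau=\tau^{-1}\cR$.

\section{Complex solutions of an associated finite system}\label{sec2}

In this section $\Lambda$ is either a \emph{ring} $\Z/q\Z$ or a \emph{segment}
$\{\alpha,\dots,\beta\}\subset\Z$. We extend $u\in\C^\Lambda$ to a sequence
$\tilde u$ on $\Z$. For a ring the extension is periodic. For a segment we set
\[
\tilde u_{\alpha-j}=\lambda^ju_\alpha,\qquad
\tilde u_{\beta+j}=\lambda^ju_\beta\qquad(j\ge1),
\]
so that $\Delta\tilde u=k\tilde u$ outside $\Lambda$. Let
$Au:=-\Delta\tilde u|_\Lambda$. The matrix $A$ is real, symmetric and
irreducible, its off-diagonal entries are nonpositive, and
$\|Au\|_\infty\le4\|u\|_\infty$. For $K>0$ and $z\in\R^\Lambda$ we put
\[
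F_K(u):=Au+K\sin u,\qquad F:=F_k,\qquad
W_z(u):=\frac12\langle Au,u\rangle-k\sum_{n\in\Lambda}\cos u_n-\langle z,u\rangle .
\]
The critical points of $W_z$ on $\R^\Lambda$ are the real solutions of $F(u)=z$.

\begin{definition}
A vector $u\in\R^\Lambda$ is \emph{stable} if
$F'(u)=A+k\operatorname{diag}(\cos u_n)$ is positive semidefinite. It is
\emph{nondegenerate} if $F'(u)$ is invertible.
\end{definition}

By the Perron--Frobenius theorem, the lowest eigenvalue of $F'(u)$ is simple and
has a positive eigenvector. If $u$ is stable and nondegenerate, then $F'(u)^{-1}$
has positive entries.

\begin{remark}\label{link}
The system is related to $(P)$ in two ways.

(i) Let $\Lambda=\Z/q\Z$, and fix integers $m_n$ with $m_{n+q}=m_n+p$. The
substitution $x=u+2\pi m$ identifies $X_{p,q}$ with $\R^\Lambda$ and turns $(P)$
into $F(u)=z$ with $z=2\pi\Delta m$. Up to a constant, $W_z$ is the sum
\eqref{action} over one period. Stability of $x\in X_{p,q}$ always refers to this
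identification, and it does not depend on $m$. Minimizers of $W_z$ exist, and
they are minimal Birkhoff solutions \cite[Section 3]{Ba}. By the formula of
MacKay and Meiss \cite{MM}, the residue of a solution equals
\begin{equation}\label{residue}
-\tfrac14\det F'(u).
\end{equation}

(ii) Let $\Lambda=\{\alpha,\dots,\beta\}$, let $x,x'$ solve $(P)$, and put
$d=x'-x$. If $u=x|_\Lambda-2\pi m$ and $u'=x'|_\Lambda-2\pi m$ with the same
$m\in\Z^\Lambda$, then
\begin{equation}\label{force}
F(u')-F(u)=(d_{\alpha-1}-\lambda d_\alpha)\,e_\alpha
+(d_{\beta+1}-\lambda d_\beta)\,e_\beta .
\end{equation}
\end{remark}

The following comparison lemma is proved in the appendix.

\begin{lemma}\label{between}
Let $u,u',z\in\R^\Lambda$ satisfy $u\le u'$, $u\ne u'$ and
$F(u)\le z\le F(u')$. Then $u<u'$. Every minimizer $v$ of $W_z$ on $[u,u']$ is a
stable solution of $F(v)=z$, and either $v\in\{u,u'\}$ or $u<v<u'$.
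\end{lemma}

\subsection{A counting principle}

We fix $z\in\R^\Lambda$, a vector $f>0$, an open set $\cO\subset\R^\Lambda$ and a
group $G$, and we allow two situations.
\begin{itemize}
\item[(G1)] $G$ is trivial and $\cO$ is bounded.
\item[(G2)] $\Lambda$ and $z$ are as in Remark~\ref{link}(i), $f=(1,\dots,1)$,
$G$ is generated by $\tau$, and $\cO$ is $G$-invariant with $\overline\cO/G$
compact.
\end{itemize}
In (G2), $\tau$ acts on $\C^\Lambda$ as a cyclic permutation followed by a real
translation. This action is free and proper, and it permutes the components of
$F_K(u)-z$. For $K\ge k$ and $t\ge0$ let
\[
Z(K,t):=\{u=a+ib:\ a\in\overline\cO,\ b\ge0,\ b\ne0,\ F_K(u)=z+itf\}.
\]
The imaginary part of the equation is
\begin{equation}\label{imag}
Ab+K\cos a\,\sinh b=tf .
\end{equation}
If $b_n=0$, then \eqref{imag} forces $b$ to vanish at the neighbors of $n$. Hence
$b>0$ on $Z(K,t)$. We call $\cO$ \emph{isolating} if $\Re u\in\cO$ whenever
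$u\in Z(K,t)$, $K\ge k$ and $t\ge0$.

\begin{proposition}\label{count}
Let $\cO$ be isolating.
\begin{itemize}
\item[(i)] For $K\ge k$ and $t>0$, the set $Z(K,t)$ consists of finitely many
$G$-orbits. Their number $N$, counted with multiplicity, does not depend on $K$
and $t$.
\item[(ii)] There are at most $N$ orbits of stable solutions of $F(v)=z$ in
$\cO$. This remains true if degenerate local minimizers of $W_z$ are counted
twice.
\end{itemize}
\end{proposition}

We use the following facts from complex analysis, see \cite{Ch}. An isolated zero
of a holomorphic map between spaces of equal dimension has a positive integer
multiplicity. This multiplicity equals $1$ exactly when the derivative is
invertible. The total multiplicity near an isolated zero is preserved under small
perturbations (Rouch\'e's theorem). Finally, through a nonisolated point of an
analytic set there passes a nonconstant holomorphic disc contained in the set.

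\begin{lemma}\label{discrete}
Let $\cO$ be isolating, $K\ge k$ and $t\ge0$. Then all points of $Z(K,t)$ are
isolated.
\end{lemma}

\begin{proof}
Since $|\sin(a_n+ib_n)|\ge\sinh b_n$, every $u=a+ib\in Z(K,t)$ satisfies
\begin{equation}\label{apriori}
K\sinh\|b\|_\infty\le\|z\|_\infty+t\|f\|_\infty+4\|a\|_\infty+4\|b\|_\infty .
\end{equation}
Modulo $G$ the real part $a$ is bounded, and hence so is $b$. Thus
$\{u\in Z(K,t):|b|\ge c\}$ is compact modulo $G$ for each $c>0$. Suppose that
nonisolated points exist. They form a relatively closed invariant subset of
$Z(K,t)$, so $|b|^2$ attains its maximum on this subset at some $u^*$. As $\cO$
is isolating, $Z(K,t)$ is an analytic subset of the open set
$\{a\in\cO,\ b>0\}$. It therefore contains a nonconstant holomorphic disc
$s\mapsto u(s)$ with $u(0)=u^*$, and this disc consists of nonisolated points.
The function $|\Im u(s)|^2$ is maximal at $s=0$, while its Laplacian is
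$2|u'(s)|^2\not\equiv0$. This contradicts the maximum principle.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{count}]
(i) Let $(K,t)$ vary in a compact subset of $[k,\infty)\times(0,\infty)$. By
\eqref{imag} and \eqref{apriori}, $|b|$ is bounded from below and from above by
positive constants. Since $\cO$ is isolating, the solutions stay, modulo $G$, in
a compact subset of $\{a\in\cO,\ b>0\}$. By Lemma~\ref{discrete} there are
finitely many orbits, and by Rouch\'e's theorem their total multiplicity is
locally constant in $(K,t)$.

(ii) Let $v\in\cO$ be a stable solution. It suffices to find, for small $t>0$, a
point of $Z(k,t)$ which tends to $v$ as $t\to0$, and two such points if $v$ is a
degenerate local minimizer. If $v$ is nondegenerate, the implicit function
theorem gives the point $v+it\,F'(v)^{-1}f+O(t^2)$.

Otherwise the kernel of $F'(v)$ is spanned by a vector $\phi>0$. Since
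$\langle\phi,f\rangle\ne0$, the map $(u,\mu)\mapsto F(u)-z-\mu f$ is a submersion
at $(v,0)$. Its zero set near this point is a holomorphic curve
\[
u(s)=v+s\phi+O(s^2),\qquad \mu(s)=O(s^2),
\]
which is real for real $s$. In particular $\Im u(s)=(\phi+O(s))\Im s>0$ for small
$s$ with $\Im s>0$. Lemma~\ref{discrete} with $t=0$ shows that
$\mu\not\equiv0$. So $\mu(s)=cs^r(1+O(s))$ with $c\in\R\setminus\{0\}$ and
$r\ge2$. For small $t>0$, the equation $\mu(s)=it$ has a small root with argument
close to $\frac{\pi}{2r}$ if $c>0$, and close to $\frac{3\pi}{2r}$ if $c<0$. Both
angles lie in $(0,\pi)$, so $u(s)\in Z(k,t)$.

Finally, let $v$ be a degenerate local minimizer. For real $s$ we have
$\frac{d}{ds}W_z(u(s))=\mu(s)\langle f,u'(s)\rangle$. Hence $c>0$ and $r\ge3$ is
odd. Then $\mu(s)=it$ has a second root, with argument close to
$\frac{5\pi}{2r}\in(0,\pi)$.
\end{proof}

\subsection{A barrier based on a Harnack inequality}

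We now apply the counting principle to the cube $\cQ:=(-\pi,\pi)^\Lambda$.

\begin{proposition}\label{cube}
Let $k>\frac43$.
\begin{itemize}
\item[(i)] A stable vector has no entry in $\cT$.
\item[(ii)] If $K\ge k$, $b>0$ and $\Im F_K(a+ib)\ge0$, then $a$ has no entry in
$\cT$.
\item[(iii)] For $\zeta\in\C^\Lambda$ with $\Im\zeta>0$, the equation
$F(u)=\zeta$ has exactly one solution $u=U(\zeta)$ with $\Re u\in\cQ$ and
$\Im u>0$. It has multiplicity one, and $U$ is holomorphic.
\item[(iv)] For $z\in\R^\Lambda$, the equation $F(v)=z$ has at most one stable
solution in $\cQ$. If this solution is a local minimizer of $W_z$, then it is
nondegenerate.
\end{itemize}
\end{proposition}

The proof rests on a discrete Harnack inequality.

\begin{lemma}\label{harnack}
Let $\kappa>0$, $j\in\Z$ and $g:\Z\to[0,\infty)$. Suppose that
$\Delta g_n\le\kappa g_n$ for all $n$ with $g_n<g_j$. Then
$g_n\ge\lambda(\kappa)^{|n-j|}g_j$ for all $n\in\Z$.
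\end{lemma}

\begin{proof}
Put $\eta_n=\lambda(\kappa)^{|n-j|}g_j-g_n$. Then $\eta_j=0$ and
$\limsup_{|n|\to\infty}\eta_n\le0$. If the claim fails, $\eta$ has a positive
maximum at some $n\ne j$. There $g_n<g_j$, so
$\Delta\eta_n\ge\kappa\eta_n>0$, which is impossible at a maximum.
\end{proof}

If $x\le x'$ solve $(P)$, then $d=x'-x$ satisfies $\Delta d\le kd$. So
Lemma~\ref{harnack} gives $d_{n\pm1}\ge\lambda d_n$ for all $n$. In the notation
of Remark~\ref{link}(ii), we conclude that
\begin{equation}\label{monotone}
x\le x'\quad\Longrightarrow\quad F(u)\le F(u'),\ \text{ and either }x=x'
\text{ or }x<x'.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{cube}]
(i) Let $u$ be stable with $u_j\in\cT$, and let $\phi>0$ be the lowest
eigenvector of $F'(u)$. Then $\Delta\tilde\phi\le k\tilde\phi$ on $\Z$, and
Lemma~\ref{harnack} gives the contradiction
\[
0\le(F'(u)\phi)_j=(2-k)\phi_j-\tilde\phi_{j-1}-\tilde\phi_{j+1}
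\le-\sigma\phi_j<0 .
\]

(ii) Suppose that $a_j\in\cT$, and put $\kappa=K\sinh(b_j)/b_j>k$. The function
$\sinh(s)/s$ increases for $s>0$. Hence at every site of $\Lambda$ with
$b_n<b_j$ we have
\[
\Delta\tilde b_n\le K\cos a_n\sinh b_n\le\kappa b_n .
\]
Outside a segment we have $\Delta\tilde b=k\tilde b\le\kappa\tilde b$. So
Lemma~\ref{harnack} applies to $\tilde b$, and we obtain the contradiction
\[
0\le\Im F_K(a+ib)_j=(2-\kappa)b_j-\tilde b_{j-1}-\tilde b_{j+1}
\le-\sigma(\kappa)b_j<0 .
\]

(iii) and (iv). By (ii), $\cQ$ is isolating for every $z$ and every $f>0$. To
compute $N$, we take $t=K$ and let $K\to\infty$. The equation becomes
\[
K^{-1}(Au-z)+\sin u=if ,
\]
and its solutions in $Z(K,K)$ are bounded by \eqref{apriori}. The limit equation
$\sin u=if$ has only the solution $u=i\operatorname{arsinh}f$ with
$\Re u\in\overline\cQ$ and $\Im u\ge0$, and its derivative there is invertible.
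Thus $N=1$. Both claims follow from Proposition~\ref{count}, where for (iii) we
take $z=\Re\zeta$, $f=\Im\zeta$ and $t=1$. The map $U$ is holomorphic by
uniqueness and the inverse function theorem.
\end{proof}

\subsection{A uniqueness result for minimal solutions}

This subsection is needed only for Theorem~\ref{cantori}.

\begin{proposition}\label{rigid}
Let $k>\frac43$. Then minimal solutions have no entry in $\cT$. Moreover, let
$x,x'$ be minimal solutions such that, for each $n$, no top lies between $x_n$
and $x_n'$. If $x_n'-x_n\to0$ as $|n|\to\infty$, then $x=x'$.
\end{proposition}

We first show that moving an entry to a top costs a fixed amount of energy.

\begin{lemma}\label{cost}
Let $k>\frac43$, let $x$ be minimal, and let $\Lambda$ be a segment. Put
$u=x|_\Lambda-2\pi m$ with $m\in\Z^\Lambda$, and let $z=F(u)$. Then $u$ minimizes
$W_z$ on $\R^\Lambda$, and
\[
W_z(v)\ge W_z(u)+\frac{3\sigma^2}{2k}\qquad
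\text{for every $v\in\R^\Lambda$ with an entry in $\cT$.}
\]
\end{lemma}

\begin{proof}
Let $r_n(s)=\cos x_n-\cos(x_n+s)-s\sin x_n$, so that $|r_n(s)|\le s^2/2$. Since
$x$ solves $(P)$, minimality means that
\[
E(\eta):=\sum_{n\in\Z}\Big(\frac12(\eta_{n+1}-\eta_n)^2+k\,r_n(\eta_n)\Big)\ge0
\]
for finitely supported $\eta$. By truncation this extends to $\eta\in\ell^2(\Z)$.
For $\xi\in\R^\Lambda$, summation by parts gives
\[
\langle A\xi,\xi\rangle=\sum_{n\in\Z}(\tilde\xi_{n+1}-\tilde\xi_n)^2
+k\sum_{n\notin\Lambda}\tilde\xi_n^2 .
\]
Therefore
\[
W_z(u+\xi)-W_z(u)=\frac12\langle A\xi,\xi\rangle
+k\sum_{n\in\Lambda}r_n(\xi_n)\ge E(\tilde\xi)\ge0 .
\]
Now let $v_j\in\cT$, and put $\phi_n=\lambda^{|n-j|}$. Then
$(A+k)\phi=(2k-\sigma)e_j$, and for real $s$ we find
\begin{align*}
\frac{W_z(v+s\phi)+W_z(v-s\phi)}2-W_z(v)
&=\frac{s^2}2\langle A\phi,\phi\rangle
+k\sum_{n\in\Lambda}\cos v_n\,\big(1-\cos(s\phi_n)\big)\\
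&\le\frac{s^2}2(k-\sigma)-k(1-\cos s)
\le-\frac\sigma2s^2+\frac k{24}s^4 .
\end{align*}
The left-hand side is at least $W_z(u)-W_z(v)$. The choice $s^2=6\sigma/k$ gives
the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rigid}]
The first claim follows from Lemma~\ref{cost} with $v=u$. For the second, let
$\Lambda$ be a segment, and choose $m$ such that $u=x|_\Lambda-2\pi m$ and
$u'=x'|_\Lambda-2\pi m$ lie in $\cQ$. Both vectors are stable by
Lemma~\ref{cost}. Put $z=F(u)$ and $\rho=3\sigma^2/(8\pi k)$.

Let $\zeta\in\R^\Lambda$ with $\|\zeta-z\|_1<2\rho$, and let $v$ minimize
$W_\zeta$ on $\overline\cQ$. Then
\[
W_z(v)-W_z(u)\le\langle\zeta-z,v-u\rangle<4\pi\rho=\frac{3\sigma^2}{2k},
\]
so $v\in\cQ$ by Lemma~\ref{cost}. By Proposition~\ref{cube}(iv), $v=:V(\zeta)$ is
nondegenerate, and it is the only stable solution of $F(v)=\zeta$ in $\cQ$.
Consequently $V$ is real analytic, and $V'=F'(V)^{-1}$ is positive definite with
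positive entries.

Next let $\|\zeta-z\|_1<\rho$, and let $f>0$ with $\|f\|_1=1$. Near each point of
$(-\rho,\rho)$, the map $t\mapsto V(\zeta+tf)$ has a holomorphic extension. Since
$V'f>0$, this extension has positive imaginary part for nearby $t$ with
$\Im t>0$, and so it agrees there with $U(\zeta+tf)$. By Schwarz reflection,
\[
\Phi(t):=\langle f,U(\zeta+tf)\rangle
\]
extends holomorphically to the disc $|t|<\rho$, with $|\Re\Phi|<\pi$. Then
$\tan(\Phi/4)$ is bounded by $1$. As $\Phi(0)$ is real, Cauchy's estimate gives
\[
\langle f,V'(\zeta)f\rangle=\Phi'(0)\le4/\rho .
\]
Letting $f\to e_j$, we see that the diagonal entries of $V'(\zeta)$ are at most
$4/\rho$. By positive definiteness the same holds for all entries. Hence
\[
\|u'-u\|_\infty\le\frac4\rho\,\|F(u')-F(u)\|_1
\qquad\text{if }\|F(u')-F(u)\|_1<\rho .
\]
The number $\rho$ does not depend on $\Lambda$. For $\Lambda=\{-L,\dots,L\}$,
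formula \eqref{force} shows that $\|F(u')-F(u)\|_1\to0$ as $L\to\infty$.
Therefore $x=x'$.
\end{proof}

\section{Proof of the symmetry results}\label{sec3}

We begin with Theorem~\ref{main}. The case $q=1$ is elementary, since the
solutions are then given by $x_0\in\pi\Z$. So let $q\ge2$, and assume (K) or (R).

The sequences in $X_{p,q}$ without an entry in $\cT$ form a disjoint union of
open cubes $\{|x_n-2\pi m_n|<\pi\text{ for all }n\}$. Since
$x_n+2\pi j=(\tau^{np+jq}x)_0$, the sets
\[
\cQ_i:=\{x\in X_{p,q}:\ (\tau^lx)_0<\pi\text{ for }l\le i,\quad
(\tau^lx)_0>\pi\text{ for }l>i\},\qquad i\in\Z,
\]
are among these cubes. We have $\tau\cQ_i=\cQ_{i-1}$, and every Birkhoff sequence
without an entry in $\cT$ lies in some $\cQ_i$.

If (R) holds, we use the symmetries $x_n\mapsto2\pi-x_n$ and
$x_n\mapsto x_n+2\pi n$. They replace $p$ by $-p$ and by $p+q$, respectively, and
they preserve the assertions of the theorem. This leaves two cases, in which we
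introduce a number $\ell$ and a new variable $y=y(x)$:
\begin{align*}
&\text{(R1)}\quad p=1, &&\ell=2\pi, &&y_n=x_n-\pi;\\
&\text{(R2)}\quad 2p=q+1, &&\ell=\pi, &&y_n=x_n-(n+1)\pi .
\end{align*}
In both cases $y_{n+q}=y_n+\ell$, and $(P)$ becomes
\begin{equation}\label{yeq}
\Delta y_n=\varepsilon_nk\sin y_n,
\end{equation}
with $\varepsilon_n=-1$ in (R1) and $\varepsilon_n=(-1)^{n+1}$ in (R2). The
translation $\tau$ acts as $y_n\mapsto y_{n+1}$ in (R1) and as
$y_n\mapsto y_{n+2}$ in (R2). The reflection $\cR$ acts as $y_n\mapsto-y_{-n}$.

\begin{lemma}\label{step1}
Up to translation, $X_{p,q}$ contains exactly one stable Birkhoff solution. It
minimizes the energy per period and is nondegenerate.
\end{lemma}

\begin{proof}
A minimizer of the energy per period is a stable Birkhoff solution. If (K) holds,
every stable Birkhoff solution has a translate in $\cQ_0$ by
Proposition~\ref{cube}(i), and the claim follows from
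Proposition~\ref{cube}(iv).

Now let $k\le\frac43$, and assume (R1) or (R2). We put
\[
\cO_j:=\{x\in X_{p,q}:\ y_n<0\text{ for }n<j,\quad y_n>0\text{ for }n>j\},
\qquad\cO:=\bigcup_{j\in\Z}\cO_j .
\]
The set $\cO_j$ is the open box given by $|y_j|<\ell$ and $0<y_n<\ell$ for
$j<n<j+q$. These boxes form a locally finite family, and $\cO$ satisfies (G2). By
Proposition~\ref{count}(ii), the following three steps complete the proof.

\emph{Step one: $\cO$ contains every Birkhoff solution.} Such a solution
satisfies $x<\tau x$, and hence $y_{n-1}<y_{n+1}$ for all $n$. Since $k<2$, the
number $y_{n-1}+y_{n+1}=2y_n+\varepsilon_nk\sin y_n$ has the sign of $y_n$. Thus
$y_n\ge0$ implies $y_{n+1}>0$. So $x\in\cO_j$, where $j$ is the first index with
$y_j\ge0$.

\emph{Step two: $\cO$ is isolating.} Let $x\in\overline\cO$ be the real part and
$b$ the imaginary part of a point of $Z(K,t)$. Then
$\Delta y_n=\varepsilon_nK\sin y_n\cosh b_n$, and therefore
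\begin{equation}\label{zero}
y_n=0\quad\Longrightarrow\quad y_{n-1}+y_{n+1}=0 .
\end{equation}
Two consecutive zeros would force $y\equiv0$, which contradicts
$y_{n+q}=y_n+\ell$. As $x$ lies in some $\overline{\cO_j}$, there is an index $i$
with $y_n\le0$ for $n\le i$ and $y_n\ge0$ for $n>i$. By \eqref{zero}, a zero at
$n\notin\{i,i+1\}$ would produce consecutive zeros. So $y$ has at most one zero,
located at $i$ or $i+1$. Hence $x\in\cO_i\cup\cO_{i+1}$.

\emph{Step three: $N\le1$.} We evaluate $N$ at $K=2$. On a ring the matrix $A$
does not depend on $k$, so Proposition~\ref{cube} applies to $F_2$. By its part
(ii), the real part $x$ of a point of $Z(2,1)$ has no entry in $\cT$. Moreover,
for some $i$ the sequence $x$ lies in the closure of the convex set
\[
B_i=\{y_n<0\text{ for }n\le i,\quad y_n>0\text{ for }n>i\}.
\]
On $B_i$ no $y_n$ belongs to $\ell\Z$, so no $x_n$ belongs to $\cT$. The
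connected set $B_i\cup\{x\}$ therefore lies in a single cube. It contains the
affine sequence with $y_n=\ell(n-i-\frac12)/q$, which is Birkhoff. So this cube
is a translate of $\cQ_0$. Thus every orbit in $Z(2,1)$ contains a point with
real part in $\cQ_0$, and Proposition~\ref{cube}(iii) gives $N\le1$.
\end{proof}

\begin{lemma}\label{step2}
The solution of Lemma~\ref{step1} has a translate $x$ with $\cR x=\tau x$. This
sequence lies in $\cQ_0$, and the interval $[x_n,(\tau x)_n]$ contains no top
unless $q$ divides $n$.
\end{lemma}

\begin{proof}
If $x$ is a minimizer, then so is $\cR x$. Hence $\cR x=\tau^lx$ for a unique
$l\in\Z$. Replacing $x$ by $\tau^ix$ changes $l$ to $l-2i$. So we can achieve
exactly one of the values $l=0$ and $l=1$. If $l=0$, then $x_0=\pi$, which
Proposition~\ref{cube}(i) excludes for $k>\frac43$.

Under (R), Lemma~\ref{step1} holds for all $k>0$, so $(0,\infty)$ is the disjoint
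union of the two parameter sets on which $l=0$ and $l=1$. The normalized
minimizers are Birkhoff and satisfy $0\le x_0\le\pi$, so they lie in a fixed
compact subset of $X_{p,q}$. Since limits of minimizers are minimizers, both
parameter sets are closed in $(0,\infty)$. Hence $l=1$ for all $k>0$.

From $\cR x=\tau x>x$ we get $x_0<\pi<(\tau x)_0$, that is, $x\in\cQ_0$. The top
$\pi-2\pi j$ then lies in $[x_n,(\tau x)_n]$ only if $np+jq=0$.
\end{proof}

We fix $x$ as in Lemma~\ref{step2}. The map
\[
T(\xi):=\xi+\frac1{2+k}\big(\Delta\xi-k\sin\xi\big)
\]
preserves the order and commutes with $\cR$, and its fixed points are the
solutions of $(P)$. It thus maps the compact convex set
$\{\xi\in X_{p,q}:\ x\le\xi\le\tau x,\ \cR\xi=\xi\}$ into itself. This set
contains $\frac12(x+\tau x)$. By Brouwer's theorem there is a solution
$w\in X_{p,q}$ in it, and by \eqref{monotone} we have
\begin{equation}\label{defw}
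\cR w=w,\qquad w_0=\pi,\qquad x<w<\tau x .
\end{equation}

\begin{lemma}\label{step3}
\begin{itemize}
\item[(i)] The quadratic form of $-\Delta+k\cos w$ is positive definite on the
sequences supported in $\{1,\dots,q-1\}$.
\item[(ii)] Every solution $w'\in X_{p,q}$ with $x<w'<\tau x$ is comparable with
$w$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Case one: (K) holds.} Let $\Lambda\subset\{1,\dots,q-1\}$ be a segment. By
Lemma~\ref{step2} we may subtract a common vector $2\pi m$ from the restrictions
of $x,\tau x,w,w'$ to $\Lambda$ and obtain vectors $u,u',v,v'$ with
$v,v'\in[u,u']\subset\cQ$. Put $z=F(v)$. By \eqref{monotone} we have
$F(u)\le z\le F(u')$. Lemma~\ref{between} gives a stable solution of
$F(\cdot)=z$ in $[u,v]$ and another one in $[v,u']$. They coincide by
Proposition~\ref{cube}(iv). So $v$ is the unique stable solution in $\cQ$.

By Lemma~\ref{between} again, $v$ minimizes $W_z$ on $[u,u']$. It is an interior
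point of this interval, so $F'(v)$ is positive definite by
Proposition~\ref{cube}(iv). For $\xi$ supported in
$\Lambda=\{1,\dots,q-1\}$, the form in (i) equals
$\langle F'(v)\xi,\xi\rangle+\lambda(\xi_1^2+\xi_{q-1}^2)$. This proves (i).

So far we have used only that $w$ is a solution strictly between $x$ and
$\tau x$. In proving (ii) we may therefore exchange $w$ and $w'$ and assume that
$w_0'\le w_0$. Suppose that $w'\le w$ fails. Let
$\Lambda\subset\{1,\dots,q-1\}$ be a maximal segment on which $w'>w$. Then
\eqref{force} gives $F(v')\le F(v)=z\le F(u')$. By Lemma~\ref{between} there is a
stable solution of $F(\cdot)=z$ in $[v',u']$. It differs from $v$, a
contradiction.

\emph{Case two: (R1) or (R2) holds.} For $y=y(x)$, the identity $\cR x=\tau x$
gives $y_1=-y_0>0$ in (R1). In (R2) it gives $y_1=0$ and $y_2=-y_0>0$. Since
$x<\tau x$, we obtain $y_n\ge0$ for all $n\ge1$ in both cases. By reflection,
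$y(\tau x)_n\le0$ for $n\le-1$, and hence $y(\tau x)_n\le\ell$ for $n\le q-1$.
Thus the entries of $y(w)$ and $y(w')$ with indices $1,\dots,q-1$ lie in
$[0,\ell]$. In particular, $y(w)$ solves the problem
\begin{equation}\label{dirichlet}
\Delta\eta_n=\varepsilon_nk\sin\eta_n,\quad 0\le\eta_n\le\ell
\quad(0<n<q),\qquad\eta_0=0,\quad\eta_q=\ell .
\end{equation}

Let $\eta$ be any solution of \eqref{dirichlet}. If $\eta_n\in\{0,\ell\}$ for
some $0<n<q$, then both neighbors take the same value, and this propagates to
both endpoints, which is impossible. So $0<\eta_n<\ell$ for $0<n<q$. Put
$\psi(s)=\sin(\pi s/\ell)$ and $H=-\Delta+\varepsilon k\cos\eta$. For $0<n<q$ we
have
\begin{align*}
(H\psi(\eta))_n
&=\sum_{\pm}\big[\psi(\eta_n)+\psi'(\eta_n)(\eta_{n\pm1}-\eta_n)
-\psi(\eta_{n\pm1})\big]\\
&\qquad+\varepsilon_nk\big[\psi(\eta_n)\cos\eta_n-\psi'(\eta_n)\sin\eta_n\big].
\end{align*}
Since $\psi$ is strictly concave on $[0,\ell]$, the sum is nonnegative, and it is
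positive for $n=1$. The last term equals $k\sin^3(\eta_n/2)$ in (R1), and it
vanishes in (R2). Moreover, $\psi(\eta_n)$ vanishes for $n=0,q$ and is positive
in between. Pairing with the positive lowest eigenvector, we find that $H$ is
positive definite on $\{1,\dots,q-1\}$ with zero boundary values. For
$\eta=y(w)$ this proves (i).

Consider $T$ in the variable $y$, with the boundary values $0$ and $\ell$ held
fixed. It preserves the order, and it maps $[0,\ell]^{q-1}$ into itself because
the constants $0$ and $\ell$ solve \eqref{yeq}. We have just shown that all its
fixed points are interior and nondegenerate with index $+1$. The indices add up
to $1$, so $y(w)$ is the only fixed point. If $w_0'\le\pi$, then
$\eta=\max\{y(w),y(w')\}$ has the boundary values $0,\ell$ and satisfies
$T\eta\ge\eta$. Its iterates increase to a fixed point, whence $w'\le w$. If
$w_0'\ge\pi$, the same argument with the minimum gives $w'\ge w$.
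\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
A solution $\xi\in X_{p,q}$ with $x<\xi<\tau x$ satisfies $\xi<\tau x<\tau\xi$.
So it is Birkhoff, and it is not a translate of $x$. By Lemma~\ref{step1},
\begin{equation}\label{none}
\text{no solution in $X_{p,q}$ strictly between $x$ and $\tau x$ is stable.}
\end{equation}
In particular, $w$ is an unstable Birkhoff solution.

Let $w'\in X_{p,q}$ be any Birkhoff solution which is not a translate of $x$. It
is unstable by Lemma~\ref{step1}. Lemma~\ref{between}, applied on the ring, gives
a stable solution $\xi$ with $\tau^{-1}w'<\xi<w'$. Then $\xi<w'<\tau\xi$, so
$\xi$ is Birkhoff and hence a translate of $x$. After translating $w'$, we have
$x<w'<\tau x$. By Lemma~\ref{step3}(ii), $w'$ is comparable with $w$. If
$w'\ne w$, Lemma~\ref{between} gives a stable solution between them, contrary to
\eqref{none}. Thus $x$ and $w$ are the only Birkhoff solutions up to translation.

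The Hessian of the energy per period is positive definite at $x$ by
Lemma~\ref{step1}. At $w$ it has a negative eigenvalue, and by
Lemma~\ref{step3}(i) it is positive definite on a hyperplane. Hence its
determinant at $w$ is negative. The signs of the residues now follow from
\eqref{residue}. The remaining assertions are contained in Lemma~\ref{step2} and
\eqref{defw}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cantori}]
By Proposition~\ref{rigid}, $h(t\pm0)\notin\cT$ for all $t$. So $h$ jumps across
$\pi$, and we shift $t$ so that this happens at $t=0$. Then
$[h(t-0),h(t+0)]$ contains a top if and only if $t\in\Z$, and in that case it
contains only one. Since the numbers $t+n\omega$ are distinct modulo $1$, we also
have
\[
\sum_{n\in\Z}\big(x^+(t)_n-x^-(t)_n\big)\le2\pi .
\]
Hence the difference of any two sequences in $[x^-(t),x^+(t)]$ tends to zero as
$|n|\to\infty$.

If $t\notin\Z+\omega\Z$, no top lies between corresponding entries of $x^-(t)$
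and $x^+(t)$. Proposition~\ref{rigid} gives $x^-(t)=x^+(t)$, so $h$ is continuous
at $t$. If $t\in\Z+\omega\Z$, exactly one pair of corresponding entries is
separated by a top. Then $x^-(t)<x^+(t)$ by \eqref{monotone}, so $h$ jumps at
$t$. A minimal solution in $[x^-(t),x^+(t)]$ lies on one side of that top, and by
Proposition~\ref{rigid} it equals $x^-(t)$ or $x^+(t)$. Thus the sequences
$x^\pm(t)$ are all the minimal solutions with rotation number $\omega$.

It remains to prove the symmetry. For $n,j\in\Z$ we have
\[
x^+(t)_n+2\pi j>\pi\iff t+n\omega+j\ge0,\qquad
x^-(t)_n+2\pi j>\pi\iff t+n\omega+j>0 .
\]
Since $\Z+\omega\Z$ is dense, a minimal solution $\xi$ with rotation number
$\omega$ is determined by the set of pairs $(n,j)$ with $\xi_n+2\pi j>\pi$. For
the minimal solution $\xi=\cR x^-(t)$, this set is given by $-t+n\omega+j\ge0$.
Therefore $\cR x^-(t)=x^+(-t)$, and the entry $n=0$ gives
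$h(-t+0)=2\pi-h(t-0)$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{between}]
Let $\xi\le\xi'$ and $\xi_n=\xi_n'$. By the signs of the entries of $A$ we have
$F(\xi)_n\ge F(\xi')_n$, with equality only if $\xi$ and $\xi'$ agree at the
neighbors of $n$ in $\Lambda$. Consequently
\begin{equation}\label{strong}
\xi\le\xi'\ \text{ and }\ F(\xi)\le F(\xi')\quad\Longrightarrow\quad
\xi=\xi'\ \text{ or }\ \xi<\xi' .
\end{equation}
In particular $u<u'$. Let $v$ minimize $W_z$ on $[u,u']$. If $u_n<v_n<u_n'$, then
$F(v)_n=z_n$. If $v_n=u_n$, minimality gives $F(v)_n\ge z_n$, whereas
$F(v)_n\le F(u)_n\le z_n$. The case $v_n=u_n'$ is symmetric. So $F(v)=z$, and the
stated alternative follows from \eqref{strong}. Finally, let $\phi>0$ be the
lowest eigenvector of $F'(v)$. For one choice of sign, $v\pm s\phi\in[u,u']$ for
all small $s>0$. Hence $\langle F'(v)\phi,\phi\rangle\ge0$, and $v$ is stable.
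\end{proof}

\end{document}
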